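\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\les}{\lesssim}
\newcommand{\br}{\bar\rho}
\newcommand{\sr}{\sqrt{\bar\rho}\,}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\bS}{\mathbb S}
\newcommand{\bP}{\mathbb P}
\newcommand{\bI}{\mathbb I}
\newcommand{\ff}{\mathbf f}
\newcommand{\bs}{\mathbf s}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fe}{\mathfrak e}
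\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}

\title[Stability of viscous stars without symmetry]{Nonlinear asymptotic stability of viscous white dwarfs and gaseous stars without symmetry assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the three-dimensional compressible Navier--Stokes--Poisson equations with a physical vacuum free boundary, and remove the assumption of spherical symmetry from the asymptotic stability theory of viscous stars. If a hydrostatic equilibrium is strictly stable against radial perturbations, then every small, conormally regular perturbation with the same mass generates a unique global strong solution. This solution converges at an algebraic rate to the rigidly rotating equilibrium selected by its angular momentum, which is the original star when the angular momentum is zero. White dwarfs and all polytropes with $\gamma>4/3$ are covered.
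\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The density $\br$ of a barotropic star at rest balances pressure against self-gravitation:
\begin{equation}\label{eq}
\na p(\br)+\br\na\bar\Psi=0,\qquad \bar\Psi=-K\br,\qquad K\sigma:=\mathcal G\,|\cdot|^{-1}*\sigma,
\end{equation}
where $\mathcal G$ is the gravitational constant. We consider pressure laws with
\begin{equation}\label{P}
\begin{gathered}
p\in C^\infty((0,\infty)),\qquad p,\,p'>0,\qquad \bar\gamma:=\lim_{s\to0+}\frac{sp'(s)}{p(s)}\in(1,\infty),\\
|s^jp^{(j)}(s)|\le C_j\,p(s)\quad\text{for }0<s\le1,\ j\ge1,
\end{gathered}
\end{equation}
and denote the enthalpy by $i(s)=\int_0^s\tau^{-1}p'(\tau)d\tau$. Polytropes $p=\mathrm{const}\cdot\rho^\gamma$, $\gamma>1$, satisfy \eqref{P}. So does the white dwarf law, which is $\rho^{5/3}$ times a smooth positive function of $\rho^{2/3}$.

We fix a continuous radial solution $\br$ of \eqref{eq} that is positive exactly on a ball, and choose the unit of length so that this is the unit ball $B$. Put $w=1/i'(\br)$. The second variation of the energy at $\br$ is
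\[
\cB(\sigma)=\int_B\big(w^{-1}\sigma^2-\sigma K\sigma\big)dx,\qquad \sigma\in Y^*:=L^2(B,w^{-1}dx).
\]
We call $\br$ \emph{radially stable} if
\begin{equation}\label{S}
\cB(\sigma)>0\quad\text{for every radial }\sigma\in Y^*\setminus\{0\}\text{ with }\textstyle\int\sigma=0 .
\end{equation}

Luo, Xin and Zeng \cite{LXZ} proved the nonlinear asymptotic stability of viscous polytropes with $4/3<\gamma<2$. Luo, Wang and Zeng \cite{LWZ} extended this to pressure laws with
\begin{equation}\label{43}
sp'(s)\ge\tfrac43p(s)\ \text{ for }0<s\le\br(0),\qquad\bar\gamma>\tfrac43,
\end{equation}
which include white dwarfs and all polytropes with $\gamma>4/3$. Condition \eqref{43} implies \eqref{S} (Lemma \ref{coer}). For $6/5<\bar\gamma<2$, Cheng, Lin and Wang \cite{CLW} then replaced \eqref{43} by the sharp linear condition, namely positivity of the radial second variation.

In all these theorems the motion is spherically symmetric, so the star can neither change its shape nor rotate. Our purpose is to prove that \eqref{S} implies nonlinear asymptotic stability for perturbations with no symmetry at all.

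\subsection{Formulation of the problem and main theorems}
The gas occupies a domain $\Omega(t)$ that moves with the velocity $u$, and
\begin{equation}\label{NSP}
\begin{aligned}
&\rho_t+\dv(\rho u)=0,\quad \rho(u_t+u\cdot\na u)+\na p(\rho)+\rho\na\Psi=\dv S(\na u)&&\text{in }\Omega(t),\\
&\rho=0,\quad S(\na u)\mathbf n=0&&\text{on }\pa\Omega(t).
\end{aligned}
\end{equation}
Here $\rho$ is extended by zero, $\Psi=-K\rho$, $\mathbf n$ is the normal, and
\[
S(\na u)=\nu_1\big(\na u+\na u^T-\tfrac23\dv u\,I\big)+\nu_2\dv u\,I
\]
with constants $\nu_1,\nu_2>0$. We write $\nu=\frac43\nu_1+\nu_2$. For radial flows this is the problem of \cite{LWZ}.

Particles are labeled by $x\in B$, with mass distribution $\br\,dx$. The data are an embedding $X_0$ of $B$, which is the analogue of the map $r_0$ in \cite{LWZ}, and a velocity $V_0$. Thus $\rho_0(X_0)\det\na X_0=\br$ and $u_0(X_0)=V_0$. After a Galilean transformation,
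\begin{equation}\label{gal}
\int\br X_0=\int\br V_0=0 .
\end{equation}
The angular momentum is $L=\int\br X_0\times V_0$. For a motion $\eta(x,t)$ we write
\[
v=\eta_t,\quad F=\na\eta,\quad J=\det F,\quad A=F^{-1},\quad \varrho=\br/J,\quad \bS=S(\na v\,A)\cof F,
\]
where $\cof F=JA^T$. The flow map $\eta=X$ of \eqref{NSP} solves
\begin{equation}\label{lag}
\br v_t+\dv\big(p(\varrho)\cof F\big)+\br\,(\na\Psi)\circ\eta=\dv\bS,\qquad(\eta,v)|_{t=0}=(X_0,V_0).
\end{equation}
We read \eqref{lag} in $H^1(B)^*$, with $\langle\dv\bS,\varphi\rangle=-\int\bS:\na\varphi$. This encodes the stress-free boundary condition.

Let $d$ be a smooth positive radial function on $B$, equal to $1-|x|$ for $|x|\ge1/4$. The letter $Z$ denotes any of the six conormal vector fields
\[
R_l=(e_l\times x)\cdot\na,\qquad d\,\pa_l\qquad(l=1,2,3),
\]
and $Z^a$ denotes a product of $|a|$ of them. With $\|\cdot\|=\|\cdot\|_{L^2(B)}$, set
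\[
\|\phi\|_j=\sum_{|a|\le j}\|Z^a\phi\|,\qquad|\phi|_j=\sum_{|a|\le j}\|Z^a\phi\|_{L^\infty},\qquad\|\phi\|_{1,j}=\|\phi\|+\|\na\phi\|_j .
\]
Fix $\beta\in(0,1-1/\bar\gamma)$ and an integer $m$ so large that
\begin{equation}\label{delta}
2\delta:=(1+\beta)(1-9/m)-1>0 .
\end{equation}
If $\bar\gamma>4/3$, any $m\ge45$ is admissible for suitable $\beta$. A \emph{strong solution} on $[0,T]$ is a family of uniformly bi-Lipschitz maps $X(\cdot,t)$ solving \eqref{lag}, with
\[
\|X_t\|_{H^1}+\|\sr X_t\|_m\in L^\infty(0,T),\qquad\|X_t\|_{1,m}+|\na X_t|_2+\|\sr X_{tt}\|\in L^2(0,T).
\]
The size of the data is measured by
\[
\ep_0=|\na X_0-I|_2+\|\na X_0-I\|_m+\|V_0\|_{H^1}+\|\sr V_0\|_m .
\]
No compatibility condition is imposed. In particular, $\ep_0$ is small whenever $(X_0-x,V_0)$ is small in $H^{m+1}(B)$.

\begin{theorem}\label{T1}
Assume \eqref{P}, \eqref{S}, \eqref{gal} and \eqref{delta}. There are $\bar\ep,C>0$ such that, for $\ep_0\le\bar\ep$, problem \eqref{lag} has a unique global strong solution. There are rotations $Q(t)\in SO(3)$, with $Q\equiv I$ if $L=0$, such that
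\[
\sup_{t\ge0}|Q^T\na X-I|_2+\sup_{x\in B}\int_0^\infty|\na u+\na u^T|(X(x,t),t)\,dt\le C\ep_0 .
\]
The physical vacuum condition holds uniformly in time:
\[
C^{-1}\dist(y,\pa\Omega(t))\le i(\rho(y,t))\le C\dist(y,\pa\Omega(t)),\qquad y\in\Omega(t).
\]
\end{theorem}

Since $L$ is conserved, the star cannot return to rest if $L\ne0$. Let $\bI[\rho]=\int\rho\,(|y|^2I-y\otimes y)\,dy$ be the inertia tensor.

\begin{theorem}\label{T2}
Under the assumptions of Theorem \ref{T1}, there is a steady solution $(\rho_L,\ \omega_L\times y,\ \Omega_L)$ of \eqref{NSP}, with the mass of $\br$ and angular momentum $L$, such that
\begin{gather*}
\|i(\rho(t))-i(\rho_L)\|_{L^\infty(\mathbb R^3)}+\dist_H(\pa\Omega(t),\pa\Omega_L)+|\bI[\rho(t)]^{-1}L-\omega_L|\le C\ep_0(1+t)^{-\delta},\\
(1+t)^{\frac{1+\beta}2}\|\tilde u\|_{H^1(\Omega(t))}+(1+t)^{\frac12}\|\tilde u\|_{L^\infty(\Omega(t))}\le C\ep_0 .
\end{gather*}
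Here $\tilde u=u-(\bI[\rho(t)]^{-1}L)\times y$ and $\dist_H$ is the Hausdorff distance. The limit depends on the data only through $L$. If $L\ne0$, it is axisymmetric about $L$ and $\omega_L\parallel L$. If $L=0$, then $\rho_L=\br$, $\omega_L=0$ and $\tilde u=u$.
\end{theorem}

The theorems apply to every white dwarf and to every polytrope with $\gamma>4/3$. They require more smoothness of $p$ and of the data than the radial theorems of \cite{LWZ,CLW}. We do not claim that $m$ or $\delta$ is optimal; for radial flows, \cite{LWZ} gives a faster rate for the boundary. The $H^1$ rate for the velocity is the same as the radial one in \cite{LWZ}.

Two obstacles appear without symmetry. First, every relabeling that preserves $\br\,dx$ is an equilibrium of \eqref{lag}, so the displacement need not decay. We use instead the sum $h$ of the enthalpy and the potential, which is constant at every equilibrium. The force is then $\br A^T\na h$.

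Second, there is no uniform bound on the normal derivative of $A$. Hence the error $\br(A^T-I)\na h$ is small relative to the dissipation only when tested against functions vanishing on $\pa B$. The main new step is to correct $h$ by solving $(\pa_r+\Lambda)k=b\,\pa_rh$ from the interior outwards. Here $\Lambda=(1-\Delta_{S^2})^{1/2}$ and $b$ is the normal-normal entry of $A-I$. For $H=h+k$, the problem is a perturbation of the linearized one in the natural dissipation norms. We then combine decay of the lowest norm with slow growth of the highest one, as in the two-tier method of Guo and Tice \cite{GT}. The remaining pointwise bound comes from a damped ordinary differential equation for the normal stress, a three-dimensional version of the equation for $\ln r_x$ in \cite{LWZ}.

\subsection{Review of related results}
For radial viscous stars, local well-posedness is due to Jang \cite{J}, and instability for $6/5<\gamma<4/3$ to Jang and Tice \cite{JT}. Density-dependent viscosities and expanding stars are treated in \cite{LXZ2,WZZ,Cao}, again with spherical symmetry.

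Earlier work on nonradial perturbations is of a different kind. The linear inviscid problem is governed by the Antonov--Lebovitz theorem; see \cite{AP,LZ}. Variational methods give Lyapunov stability for the Euler--Poisson equations, which for nonradial data is conditional on the existence of solutions \cite{Rein,LS,LinWZ}. Cheng, Lin and Wang \cite{CLW2} recently obtained an instability index and a turning point principle for axisymmetric perturbations of rigidly rotating viscous stars. Str\"ohmer and Zaj\c aczkowski \cite{SZ,St} studied nonsymmetric perturbations of self-gravitating balls under a fixed external pressure, which keeps the boundary density positive.

Conormal spaces were used for viscous free surfaces by Masmoudi and Rousset \cite{MR}, and by Gui, Wang and Wang \cite{GWW} for local well-posedness of the three-dimensional Navier--Stokes equations with a vacuum boundary. We know of no earlier global existence or asymptotic stability theorem for \eqref{NSP} near a hydrostatic equilibrium without symmetry.

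\section{Proof of Theorems \ref{T1} and \ref{T2}}

We write $r=|x|$, $n=x/r$, $\na_\tau=\na-n\pa_r$, $\Sigma=\{1/2<r<1\}$, $\bar p=p(\br)$ and $\bar g=\na\bar\Psi$. Norms of functions defined only on $\Sigma$ are taken over $\Sigma$. The norm of $H^1(B)^*$ is $\|\cdot\|_*$. The constants $c$, $C$, and those implicit in $\les$ and $\sim$, depend only on $p,\br,\mathcal G,\nu_1,\nu_2,\beta,m$.

Testing \eqref{lag} with constant vectors $e$ and with $e\times X$ shows that \eqref{gal} and $L$ are conserved. We pass to Tisserand's frame, in which the relative angular momentum vanishes. Define $Q(t)\in SO(3)$ by $Q(0)=I$ and $\dot Qe=(\bI[\rho(t)]^{-1}L)\times Qe$, and from now on let
\[
\eta=Q^TX,\qquad\xi=\eta-x,\qquad\omega=Q^T\bI[\rho(t)]^{-1}L .
\]
Then $\tilde u\circ X=Qv$, and
\begin{gather}
\int\br\,\xi=\int\br\,v=\int\br\,\eta\times v=0,\label{mom}\\
\br\,(v_t+2\omega\times v+\dot\omega\times\eta)+\ff=\dv\bS .\label{main}
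\end{gather}
To describe the force $\ff$, put $\Gamma(z)=\mathcal Gz/|z|^3$ and
\[
\psi=\Psi\circ X-\tfrac12|\omega\times\eta|^2,\qquad g=A^T\na\psi=\int\Gamma(\eta(x)-\eta(y))\br(y)dy+\omega\times(\omega\times\eta).
\]
Let $h=i(\varrho)+\psi-c_0(t)$, where $c_0(t)$ is chosen so that $\int\chi_0h=0$ for a fixed $\chi_0\in C_c^\infty(\{r<1/2\})$ with $\int\chi_0=1$. Then
\begin{equation}\label{force}
\ff=\br A^T\na h=\dv\bP+\br\,(g-\bar g),\qquad\bP=p(\varrho)\cof F-\bar pI .
\end{equation}
Finally, with $\mathcal I\phi=-r^{-2}\int_r^1s^2\phi(sn)\,ds$ on $\Sigma$, set
\[
\Pi=\br h,\qquad f_n=\ff\cdot n,\qquad q=\mathcal If_n,\qquad\kappa(t)=|\na v|_2+|\Pi|_1+|q|_2+|\dot\omega| .
\]

The theorems follow from three propositions.

\begin{proposition}\label{local}
There is $\ep_*>0$ such that, if $|\na X_0-I|_2+\|\na X_0-I\|_8\le\ep_*$ and $\ep_0<\infty$, then \eqref{lag} has a unique strong solution on an interval whose length depends only on an upper bound for $\ep_0$.
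\end{proposition}

\begin{proposition}\label{apriori}
There are $C_*\ge1$ and $\bar\ep>0$ with the following property. Let $0<\ep_0\le\bar\ep$ and $\ep=C_*\ep_0$, and let a strong solution on $[0,T]$ satisfy
\begin{equation}\label{boot}
\sup_{[0,T]}|F-I|_2\le\ep,\qquad\int_0^T(1+t)\Big(\kappa-\frac{\ep}{1+t}\Big)_+^2dt\le\ep^2 .
\end{equation}
Then \eqref{boot} holds with both right-hand sides halved, and for $t\le T$ and $x\in B$,
\begin{subequations}
\begin{gather}
\|\sr v(t)\|_m^2+\int_0^T\|v\|_{1,m}^2ds+(1+t)^{1+\beta}\big(\|v(t)\|_{H^1}^2+\|\Pi(t)\|^2\big)\les\ep^2,\label{A1}\\
\int_t^T\big(\|v\|_{1,8}+|\dot\omega|\big)ds\les\ep(1+t)^{-\delta},\label{A2}\\
\int_t^T|\na v(x,s)|\,ds\les\ep\big(e^{-c\bar p(x)t}+(1+t)^{-\delta}\big).\label{A3}
\end{gather}
\end{subequations}
\end{proposition}

Let $\Theta$ be the inverse of $i$, extended by zero to negative arguments, and let $B_2=\{r<2\}$. Then $\br=\Theta(\bar U)$, where $\bar U=\mathrm{const}+K\br$. A \emph{$\lambda$-equilibrium} is a pair $(\rho,\omega)$ such that $\rho$ has the mass of $\br$, $\int\rho\,y\,dy=0$, and
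\[
\rho=\Theta(U)1_{B_2},\qquad U=\mathrm{const}+K\rho+\tfrac12|\omega\times y|^2,\qquad\|U-\bar U\|_{C^1(\bar B_2)}+|\omega|\le\lambda .
\]

\begin{proposition}\label{unique}
If $\lambda$ is small, any two $\lambda$-equilibria, with angular momenta $L_l=\bI[\rho_l]\omega_l$, satisfy
\[
\|U_1-U_2\|_{L^\infty(B_2)}+|\omega_1-\omega_2|\les|L_1-L_2| .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1}]
We may assume $\ep_0>0$. For a strong solution $\kappa\in L^2(0,T)$, by \eqref{hb} and \eqref{qform} below. So the left sides of \eqref{boot} are continuous in $T$, and \eqref{boot} holds for small $T$. As long as it holds, \eqref{A1} and \eqref{A2} give $\|F-I\|_8\les\ep$ and $\|F-I\|_m\les\ep(1+t)^{1/2}$. Since \eqref{lag} is invariant under fixed rotations, Proposition \ref{local} with data $(\eta,v+\omega\times\eta)$ continues the solution. By Proposition \ref{apriori}, the solution is global and \eqref{boot} holds for all $T$. The stated bounds follow from \eqref{boot}, \eqref{A3} and $i(\varrho)\sim d$; see \eqref{bar}.
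\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By \eqref{A2} and \eqref{emb1}, $\eta$ and $\omega$ converge uniformly to limits $\eta_\infty$ and $\omega_\infty$ at the rate $\ep(1+t)^{-\delta}$. By \eqref{A3}, $F$ converges locally uniformly. Since $|\pa_ti(\varrho)|\les d|\na v|$, $d\les\bar p^\beta$ and $\delta<\beta$, the function $i(\varrho)$ converges uniformly at the rate $\ep(1+t)^{-\delta}$. The functions $i(\varrho)\circ\eta^{-1}$, extended by zero, are uniformly Lipschitz on $\mathbb R^3$. They therefore converge at the same rate to $i(\rho_\infty)$, where $\rho_\infty$ is the push-forward of $\br$ by $\eta_\infty$.

Since $\|\Pi\|\to0$, on $\eta_\infty(B)$ we have
\[
i(\rho_\infty)=U:=\mathrm{const}+K\rho_\infty+\tfrac12|\omega_\infty\times y|^2 .
\]
As $\ep\to0$, $\rho_\infty\to\br$ uniformly, and hence $U\to\bar U$ in $C^1(\bar B_2)$. In particular $\{U>0\}\cap B_2$ is star-shaped. It contains the open set $\eta_\infty(B)$, on whose boundary $U=0$, so the two sets coincide. Thus $(\rho_\infty,\omega_\infty)$ is a $\lambda$-equilibrium with small $\lambda$. Its angular momentum $L_\infty$ satisfies $|Q(t)L_\infty-L|\les\ep(1+t)^{-\delta}$, so $|L_\infty|=|L|$.

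Rotate this equilibrium to obtain one, $(\rho_L,\omega_L)$, with angular momentum $L$. By Proposition \ref{unique} it is determined by $L$. It therefore equals $(\br,0)$ if $L=0$. Otherwise it is invariant under rotations about $L$, and hence is a steady solution. Now apply Proposition \ref{unique} to $(\rho_L,\omega_L)$ and $(\rho_\infty(Q(t)^T\cdot),Q(t)\omega_\infty)$. Since $\pa_rU\le-c$ near $\{U=0\}$, this gives the first estimate of the theorem.

The $H^1$ estimate is contained in \eqref{A1}. For the $L^\infty$ estimate, let $v_l$ be the component of $v$ in spherical harmonics of degree $l$. For $r\ge1/2$ and $\lambda>0$,
\[
\|v_l(r\,\cdot)\|_{L^2(S^2)}^2\les\lambda\|v\|_{H^1}^2+\lambda^{-1/\beta}(1+l)^{-2m}\|\sr v\|_m^2 .
\]
For $\lambda>1/8$ this is the trace theorem. For $\lambda\le1/8$, compare with the average over $[r-2\lambda,r-\lambda]$, where $\lambda\br\gtrsim\lambda^{1/\beta}$. With $\lambda=(1+t)^\beta(1+l)^{-2m\beta/(1+\beta)}$, the right side is $\les\ep^2(1+t)^{-1}(1+l)^{-18}$ by \eqref{delta}. Summing over $l$ gives the bound on $\Sigma$. On $\{r<1/2\}$ it follows from $H^2\subset L^\infty$ and interpolation in \eqref{A1}.
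\end{proof}

Proposition \ref{apriori} is proved in Sections \ref{s1}--\ref{s5}. There we assume \eqref{boot} with $\ep$ small and $C_*$ large, so that $|\omega|\le C\ep_0\le\ep$ and $\int_0^T\kappa^2\les\ep^2$. No constant depends on $C_*$ or $T$. The other two propositions are proved in Section \ref{s6}.

\subsection{Preliminaries}\label{s1}
\emph{The equilibrium.} By \eqref{P}, $i(s)\sim p'(s)\sim p(s)/s\les p(s)^\beta$ for bounded $s$. Moreover $\na i(\br)=-\bar g$ and $\bar g\cdot n=4\pi\mathcal Gr^{-2}\int_0^rs^2\br\,ds\sim r$. Hence
\begin{equation}\label{bar}
i(\br)\sim p'(\br)\sim d,\qquad\bar p\sim d\br,\qquad d\les\bar p^\beta,\qquad\na\br=-w\bar g,\qquad w\sim\br/d .
\end{equation}
Let $\mathcal S$ be the class of functions $\phi$ with $|\phi|_j<\infty$ for all $j$. It contains $\br$, $\bar g$, $\na\bar g$, $d\na\ln\br$ and $(d/p'(\br))^{\pm1}$. In the interior this is elliptic regularity. Near $\pa B$, it holds because the algebra generated by smooth functions and the bounded functions $\br$, $\bar g\cdot n$, $d/p'(\br)$, $\br^jp^{(j+1)}(\br)/p'(\br)$ is closed under $d\pa_r$.

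\emph{Conormal calculus.} The fields $Z$ are tangent to $\pa B$, so they can be integrated by parts without boundary terms. This gives the standard inequalities (see \cite{Gues})
\begin{equation}\label{GN}
\|\phi\|_l\les\|\phi\|^{1-l/j}\|\phi\|_j^{l/j},\qquad\|Z^a\phi\|_{L^{2j/l}}\les|\phi|_0^{1-l/j}\|\phi\|_j^{l/j}\qquad(|a|\le l\le j).
\end{equation}
By H\"older's inequality, for $|a|+|a'|\le j$,
\begin{equation}\label{prod}
\begin{aligned}
\|Z^a\phi_1Z^{a'}\phi_2\|&\les|\phi_1|_0\|\phi_2\|_j+\|\phi_1\|_j|\phi_2|_0,\\
\|[Z^a,\phi_1]\phi_2\|&\les|\phi_1|_1\|\phi_2\|_{j-1}+\|\phi_1\|_j|\phi_2|_0 .
\end{aligned}
\end{equation}
The same holds on $\Sigma$, where the fields $d\pa_r$ and $R_l$ give equivalent norms.

We write $\cO_0$ for any expression $\Phi(x,F)$ with all derivatives $Z_x^a\pa_F^l\Phi$ bounded for $F$ near $I$, and $\cO_1$ if in addition $\Phi(x,I)=0$. For example,
\[
\bS=S(\na v)+\cO_1\na v,\qquad\bP=\bar p\,\cO_1,\qquad\iota:=(i(\varrho)-i(\br))/d=\cO_1 .
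\]
Put
\[
\Xi=\|F-I\|_m+|\omega|,\qquad\fr=\kappa\,\Xi,\qquad\fr_0=0,\qquad\fr_j=\fr\quad(j\ge1).
\]
The chain rule and \eqref{GN} give, for $0\le j\le m$,
\begin{equation}\label{tame}
|\cO_1|_2\les\ep,\qquad\|\cO_1\|_j\les\|F-I\|_j,\qquad\|\cO_1\na v\|_j\les\ep\|\na v\|_j+\fr_j .
\end{equation}
For $j=0$ the factor $\cO_1$ is always estimated in $L^\infty$, which is why $\fr_0=0$.

We call $a$ \emph{angular}, and write $Z^a=R^a$, if only the fields $R_l$ occur; this includes $|a|=0$. If $a$ is not angular, then $\|d^{-1}Z^a\phi\|\les\|\na\phi\|_{|a|-1}$. Accordingly, set $\cV_a=H^1(B)$ for angular $a$ and $\cV_a=H_0^1(B)$ otherwise, so that $Z^av\in\cV_a$. By Hardy's inequality,
\begin{equation}\label{H-1}
\|\phi\|_{H^{-1}}\les\|d\phi\|,\qquad\|\phi_1\phi_2\|_{H^{-1}}\les|\phi_1|_1\|\phi_2\|_{H^{-1}},\qquad\|\br\na\phi\|_{H^{-1}}\les\|\br\phi\| .
\end{equation}
The operator $\br Z^a\br^{-1}$ equals $Z^a$ for angular $a$. In general it differs from $Z^a$ by lower-order terms with coefficients in $\mathcal S$. Since $[Z,\pa_l]$ is a smooth vector field, it follows that
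\begin{equation}\label{comm}
\begin{gathered}
\|\br Z^a\br^{-1}\dv\mathbb G\|_{\cV_a^*}\les\|\mathbb G\|_{|a|},\\
\|\br Z^a\br^{-1}\dv S(\na v)-\dv S(\na Z^av)\|_{\cV_a^*}\les\|\na v\|_{|a|-1}.
\end{gathered}
\end{equation}

\begin{lemma}
We have
\begin{gather}
|d^{1/2}\phi|_j\les\|\phi\|_{j+2},\qquad\|\phi\|_{C^{1/2}(\bar B)}\les\|\phi\|_{1,2},\label{emb1}\\
|\phi|_2\les\|\pa_r\phi\|+\|\phi\|_8\quad\text{on }\Sigma.\label{emb2}
\end{gather}
\end{lemma}

\begin{proof}
In the variables $(-\ln d,n)$, the shell $\Sigma$ is a half-cylinder, on which $\|\phi\|_j\sim\|d^{1/2}\phi\|_{H^j}$. Sobolev's inequality gives the first bound. In particular $|\na\phi|\les d^{-1/2}\|\phi\|_{1,2}$, and integration gives the second.

For \eqref{emb2}, the angular derivatives are controlled by
\[
\sup_r\|\phi\|_{H^4(S^2)}^2\les\int_{1/2}^1\big(\|\pa_r\phi\|_{L^2(S^2)}+\|\phi\|_{L^2(S^2)}\big)\|\phi\|_{H^8(S^2)}dr .
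\]
For $\tilde\phi=d\pa_r\phi$, on each unit piece of the cylinder we have $\|\tilde\phi\|_{H^3}^2\les\|d^{-1/2}\tilde\phi\|_{L^2}\|d^{1/2}\tilde\phi\|_{H^6}\les\|\pa_r\phi\|\|\phi\|_7$. This bounds $|\tilde\phi|_1$.
\end{proof}

\emph{Weighted spaces.} Let $Y=L^2(B,w\,dx)$, and let $W=H^1+dL^2$ with the norm $\inf\{\|\phi_1\|_{H^1}+\|\phi_2\|:\phi=\phi_1+d\phi_2\}$. On $\Sigma$ we have $\int_r^1w\,ds\les\br(r)$. By the trace theorem on spheres, $W\subset Y$, and the embedding $H^1\subset Y$ is compact. For a vector field $\varphi\in H^1$ put
\[
\sigma_\varphi=-\dv(\br\varphi)=w\big(\bar g\cdot\varphi-p'(\br)\dv\varphi\big).
\]
Then $\|\sigma_\varphi/w\|_W\les\|\varphi\|_{H^1}$. Since $K:(H^1)^*\to H^1$ is bounded, also $\|K\sigma_\varphi\|_{H^1}\les\|\varphi\|$. For $\phi\in Y$ we define $\langle\br\na\phi,\varphi\rangle=\int\phi\,\sigma_\varphi$, so that $\|\br\na\phi\|_*\les\|\phi\|_Y$. As $\br$ decreases, Hardy's inequality gives
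\begin{equation}\label{hardy}
\Big\|\br\int_{1/2}^r|\phi|\,ds\Big\|_{L^2(1/2,1)}\les\|d\br\phi\|_{L^2(1/2,1)} .
\end{equation}

\begin{lemma}
For $\phi\in Y$ and $\zeta\in W$,
\begin{gather}
\|\br\phi\|\les\|\br\na\phi\|_{H^{-1}}+\Big|\int\chi_0\phi\Big|,\label{necas}\\
\Big|\int w\phi\zeta\Big|\les\big(\|\br\phi\|+\|\br\na\phi\|_*\big)\|\zeta\|_W .\label{dual}
\end{gather}
\end{lemma}

\begin{proof}
We use the usual Whitney localization. Cover $B$ by balls $B_l$ with bounded overlap and radii comparable to $d$, with a partition of unity $\chi_l$ satisfying $|\na\chi_l|\les1/d$. Let $\phi_l$ be the mean of $\phi$ on $B_l$. Ne\v cas' inequality $\|\phi-\phi_l\|_{L^2(B_l)}\les\|\na\phi\|_{H^{-1}(B_l)}$ is scale invariant, and $|\na\br|\les\br/d$. Therefore
\[
\sum_l\|\br(\phi-\phi_l)\|_{L^2(B_l)}^2\les\sum_l\|\br\na\phi\|_{H^{-1}(B_l)}^2\les\|\br\na\phi\|_{H^{-1}}^2 .
\]
For $\tilde\phi=\sum\chi_l\phi_l$ we have $\na\tilde\phi=\sum(\phi_l-\phi)\na\chi_l$. So $\|\br(\phi-\tilde\phi)\|+\|d\br\na\tilde\phi\|\les\|\br\na\phi\|_{H^{-1}}$. Applying the interior Poincar\'e inequality to $\tilde\phi$ and \eqref{hardy} to $\pa_r\tilde\phi$ gives \eqref{necas}.

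For $\zeta\in dL^2$, \eqref{dual} follows from \eqref{bar}. Fix from now on a smooth radial cutoff $\chi$, equal to $0$ for $r\le5/8$ and to $1$ for $r\ge3/4$. For $\zeta\in H^1$ take $\varphi=\chi\zeta\bar g/|\bar g|^2$. Then $w\zeta=\sigma_\varphi+\br\dv\varphi+(1-\chi)w\zeta$, which gives \eqref{dual}.
\end{proof}

The next lemma is classical. Its first part is the Antonov--Lebovitz theorem, and its second part rests on a sum of squares also used in \cite{LWZ}. We include the proof to cover all $\bar\gamma$.

\begin{lemma}\label{coer}
Under \eqref{S}, $\cB(\sigma)\sim\|\sigma\|_{Y^*}^2$ on $Y_0^*=\{\sigma\in Y^*:\int\sigma=0,\ \int x\sigma=0\}$. Moreover, \eqref{43} implies \eqref{S}.
\end{lemma}

\begin{proof}
Since $K:Y^*\to Y$ is compact, it suffices to prove that $\cB>0$ on $Y_0^*\setminus\{0\}$. On spherical harmonics of degree $l$, $K$ has the kernel
\[
K_l(r,s)=\frac{4\pi\mathcal G}{2l+1}\frac{\min(r,s)^l}{\max(r,s)^{l+1}} .
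\]
Degree $0$ is covered by \eqref{S}. The positive function $e=-\pa_r\br$ satisfies $\int K_1(r,s)e(s)s^2ds=e/w$. Thus in degree $1$ the form, evaluated on a radial profile $\phi e$, is a positive multiple of
\[
\iint K_1(r,s)e(r)e(s)(\phi(r)-\phi(s))^2r^2s^2\,dr\,ds .
\]
It vanishes only for constant $\phi$, and then $\int x\sigma=0$ forces $\phi=0$. For $l\ge2$ use $0<K_l\le\frac35K_1$.

A radial $\sigma$ with zero mean equals $\sigma_{\zeta n}$, where $\zeta=-(r^2\br)^{-1}\int_0^rs^2\sigma\,ds$. We claim that
\[
\cB(\sigma)\ge\int\Big\{\big(\br p'(\br)-\tfrac43\bar p\big)\big(\zeta'+2\zeta/r\big)^2+\tfrac43\bar p\big(\zeta'-\zeta/r\big)^2\Big\}dx .
\]
For $\sigma\in C_c^\infty(\{0<r<1\})$ this is an equality, by $\int\sigma K\sigma=4\pi\mathcal G\int\br^2\zeta^2$ and integration by parts. Under \eqref{43}, the general case follows by density and Fatou's lemma. If the right side vanishes, then $\zeta/r$ is constant, and the constant is zero because $\bar\gamma>4/3$.
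\end{proof}

\emph{The gravitational terms.} Let $G=\na(\psi-\bar\Psi)=F^Tg-\bar g$. The linearizations of $\psi_t$ and $g_t$ at $\eta=x$, $\omega=0$ are
\[
\psi'[v]=\bar g\cdot v-K\sigma_v,\qquad g'[v]=\int D\Gamma(x-y)(v(x)-v(y))\br(y)dy,
\]
and $\na\psi'[v]=\na v^T\bar g+g'[v]$.

\begin{lemma}\label{grav}
For $0\le j\le m$,
\begin{gather*}
|g-\bar g|_2+|G|_2\les\ep,\qquad\|g-\bar g\|_j+\|G\|_j\les\|F-I\|_j+|\omega|,\\
|g_t|_0+|G_t|_0\les\kappa,\qquad|g_t|_2\les\|v\|_{1,4}+|\dot\omega|,\qquad\|g'[v]\|_j+\|\na\psi'[v]\|_j\les\|\na v\|_j,\\
\|g_t-g'[v]\|_j+\|G_t-\na\psi'[v]\|_j\les\ep\big(\|v\|_{1,j}+|\dot\omega|\big)+\fr_j .
\end{gather*}
\end{lemma}

\begin{proof}
The bounds for $G$ follow from those for $g$ by \eqref{prod}. The centrifugal term is estimated directly, using \eqref{mom} and Poincar\'e's inequality. For the Newtonian part, write $\phi^\sharp=\phi(x)-\phi(y)$ and $\phi^\flat=|\phi^\sharp|/|x-y|$. The kernels of $g-\bar g$, $g'[v]$ and $g_t-g'[v]$ are
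\[
\int_0^1D\Gamma(x-y+s\xi^\sharp)\xi^\sharp ds,\qquad D\Gamma(x-y)v^\sharp,\qquad\int_0^1D^2\Gamma(x-y+s\xi^\sharp)[\xi^\sharp,v^\sharp]ds,
\]
and $|x-y+s\xi^\sharp|\sim|x-y|$. Moving $x$ and $y$ together along the flow of $Z$ gives
\[
Z\int\Phi(x,y)\br(y)dy=\int\big(Z_x+Z_y+c_Z(y)\big)\Phi\;\br(y)dy,\qquad c_Z=\br^{-1}\dv(\br Z)\in\mathcal S .
\]
Also $(Z_x+Z_y)\phi^\sharp=(Z\phi)^\sharp$. So $Z^a$ of each of the three quantities is bounded by a sum of terms
\[
\int|x-y|^{-2}\prod_l(Z^{a_l}\phi_l)^\flat\,dy,\qquad\sum_l|a_l|\le|a|,\quad\phi_l\in\{\xi,v\}.
\]
In the first case all factors are $\xi$, and there is at least one. In the second there is a single factor $v$. In the third there is exactly one factor $v$ and at least one factor $\xi$.

Now $\phi^\flat\le\int_0^1|\na\phi|(x+s(y-x))ds$. Hence the norm of $\phi^\flat$ in $L^P(|x-y|^{-2}dxdy)$ is $\les\|\na\phi\|_{L^P}$ for $1\le P\le\infty$. The $L^2$ bounds follow from the Cauchy--Schwarz inequality in $y$, H\"older's inequality and \eqref{GN}. The $L^\infty$ bounds are immediate, except for $|g_t|_2$. There we use $(Z^{a}v)^\flat\les|x-y|^{-1/2}\|v\|_{1,4}$ for $|a|\le2$, which follows from \eqref{emb1}.
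\end{proof}

In particular,
\begin{equation}\label{hb}
\na h=\na(d\iota)+G,\qquad|\na h|_1\les\ep .
\end{equation}

\subsection{The corrected enthalpy}\label{s2}
Let $\Lambda=(1-\sum R_l^2)^{1/2}$, acting on each sphere. For $\phi$ on $\Sigma$ put
\[
\cP\phi(r)=\int_{1/2}^re^{-(r-s)\Lambda}\phi(s)\,ds,
\]
extended by zero to $r\le1/2$. Then $(\pa_r+\Lambda)\cP\phi=\phi$, and $\cP$ commutes with each $R_l$.

\begin{lemma}\label{Pop}
We have $\|\cP\phi\|_{H^1}\les\|\phi\|$. If $\phi_1$ vanishes near $r=1/2$ and $|a|=j$, then
\begin{align}
\|\br R^a\cP(\phi_1\pa_r\phi_2)\|&\les|\phi_1|_1\|\br\phi_2\|_j+\|\phi_1\|_j|\br\phi_2|_1,\label{P1}\\
\|R^a\cP(\phi_1\pa_r(d\phi_2))\|_W&\les|\phi_1|_1\|\phi_2\|_j+\|\phi_1\|_j|\phi_2|_1 .\label{P2}
\end{align}
For $j=0$, the last term in each line may be omitted.
\end{lemma}

\begin{proof}
Expand in spherical harmonics. Young's inequality in $r$ and the monotonicity of $\br$ give $\|\Lambda\cP\phi\|\les\|\phi\|$ and $\|\br\Lambda\cP\phi\|\les\|\br\phi\|$. The first bound yields the $H^1$ estimate. By \eqref{hardy}, $\|\br\cP\phi\|\les\|d\br\phi\|$.

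For $\phi$ vanishing near $r=1/2$, integration by parts and the identity $1-s=(1-r)+(r-s)$ give
\[
\cP\pa_r\phi=\phi-\Lambda\cP\phi,\qquad\cP\pa_r(d\phi)=d\,(\phi-\Lambda\cP\phi)-\cP\Lambda\cP\phi .
\]
Thus $\|\br\cP\pa_r\phi\|\les\|\br\phi\|$ and $\|\cP\pa_r(d\phi)\|_W\les\|\phi\|$. Now write
\[
R^a(\phi_1\pa_r\phi)=\pa_r(\phi_1R^a\phi)+\big\{[R^a,\phi_1]\pa_r\phi-\pa_r\phi_1\,R^a\phi\big\}.
\]
For $\phi=\phi_2$, the brace multiplied by $d\br$ is bounded in $L^2$ by the right side of \eqref{P1}, by \eqref{prod}. For $\phi=d\phi_2$, the brace itself is bounded in $L^2$ by the right side of \eqref{P2}. The operator bounds above finish the proof.
\end{proof}

Define
\[
b=\chi\,(n\cdot An-1)=\cO_1,\qquad k=\cP(b\,\pa_rh),\qquad H=h+k .
\]
Let $H_a=R^aH$ for angular $a$, and $H_a=Z^ah$ otherwise. For $0\le j\le m$ set
\[
D_j^2=\sum_{|a|\le j}\big(\|Z^av\|_{H^1}^2+\|\br\na H_a\|_{\cV_a^*}^2\big),\qquad\fe_j=\ep D_j+\fr_j,\qquad\cF_j=\sum_{|a|\le j}\|R^a\ff\|_* .
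\]
By \eqref{force}, \eqref{hb} and Lemmas \ref{grav} and \ref{Pop},
\begin{equation}\label{finite}
\sum_{|a|\le m}\|H_a\|_Y+\|\Pi\|_m+\cF_m\les\Xi .
\end{equation}
So all quantities absorbed below are finite. Let $\cT\sigma=\sigma/w-K\sigma$ be the operator of the form $\cB$.

\begin{lemma}\label{key}
For $0\le j\le m$ and $|a|\le j$,
\begin{gather}
\|\br H_a\|\les D_j,\qquad\|\Pi\|_j+\cF_j\les D_j+\fr_j,\qquad|\dot\omega|\les\ep D_0,\label{K1}\\
\|q\|\les\cF_1,\qquad\|q\|_{m-1}\les D_m+\fr .\label{K2}
\end{gather}
Moreover, for some function $c_1(t)$,
\begin{equation}\label{sys}
\br v_t-\dv S(\na v)+\br\na H=\cN,\qquad H_t=\cT\sigma_v+\cR+c_1(t),
\end{equation}
where $\|R^a\cN\|_*+\|R^a\cR\|_W\les\fe_j$ for all angular $a$ with $|a|\le j$.
\end{lemma}

\begin{proof}
\emph{Step 1. Bounds for $\Pi$, $k$ and $q$.} We have $H=h$ on the support of $\chi_0$. So $\int\chi_0H=0$ and $|\int\chi_0H_a|\les\|\br H\|$, and \eqref{necas} gives $\|\br H_a\|\les D_j$. By \eqref{P1}, $\|\br R^ak\|\les\ep\|\Pi\|_j+\fr_j$. Since $\|\Pi\|_j\sim\sum_{|a|\le j}\|\br Z^ah\|$, absorption yields
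\begin{equation}\label{kb}
\|\Pi\|_j\les D_j+\fr_j,\qquad\|\br R^ak\|\les\fe_j .
\end{equation}

Given $\phi\in L^2(\Sigma)$, let $\Phi=\int_{1/2}^r\phi\,ds$, extended by zero. Then $\int q\phi=-\int f_n\Phi$. Write $\Phi=(1-\sum R_l^2)\Lambda^{-2}\Phi$, where $\Lambda^{-2}\Phi$ and $R_l\Lambda^{-2}\Phi$ have $H^1$ norms $\les\|\phi\|$. The same computation applies to $R^aq$, so $\|R^aq\|\les\cF_{|a|+1}$. The other derivatives of $q$ are obtained from $d\pa_rq=df_n-2dq/r$ and $\|d\ff\|_{j-1}\les\|\Pi\|_j+\fr$. Hence
\begin{equation}\label{qb}
\|q\|_{j-1}\les\cF_j+D_j+\fr\qquad(j\ge1).
\end{equation}

\emph{Step 2. The force.} On $\Sigma$ let
\[
N=(\cof F)n,\qquad\bs=\chi\Big(\frac N{N\cdot n}-n\Big).
\]
The vector $N$ is the cross product of two tangential derivatives of $\eta$. Thus $\bs$ is a smooth function of $x$ and the $R_l\xi$, and vanishes when the latter do. Commuting $\na$ with $R_l$, we obtain
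\begin{equation}\label{sb}
|\bs|_2+|\na\bs|_1\les\ep,\qquad\|\bs\|_m+\|\na\bs\|_{m-1}\les\Xi .
\end{equation}
We have $\ff=J^{-1}N\br\,\pa_rh+A^T\na_\tau\Pi$ and $f_n=J^{-1}(N\cdot n)\br\,\pa_rh+\cO_1\na_\tau\Pi$. Therefore
\[
\chi(\ff-\br\na h)=f_n\bs+n\,\br\,b\,\pa_rh+\cO_1\na_\tau\Pi .
\]
Since $n\,b\,\pa_rh=\na k-\na_\tau k+n\Lambda k$, this gives the basic identity
\begin{equation}\label{id}
\ff-\br\na H=f_n\bs+\br\,(n\Lambda k-\na_\tau k)+\sum_Z\cO_1\,\br Zh\qquad\text{in }B .
\end{equation}

Apply $R^a$, $|a|=j$, and test with $\varphi\in H^1$. In the terms with $k$, move $\Lambda$ and $\na_\tau$ onto the test function and use \eqref{kb}. In the last sum, move one field onto the test function and use \eqref{prod}; this gives $\ep\|\Pi\|_j+\fr_j$. Both contributions are $\les\fe_j\|\varphi\|_{H^1}$.

By \eqref{sb}, $\bs$ is Lipschitz, so $\|\bs R^af_n\|_*\les\ep\cF_j$. For $j\ge1$, the relation $f_n=r^{-2}\pa_r(r^2q)$ with $q|_{r=1}=0$ gives
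\[
\langle[R^a,\bs]f_n,\varphi\rangle=-\int[R^a,\bs]q\cdot\pa_r\varphi-\int[R^a,\pa_r\bs]q\cdot\varphi .
\]
The first integral is estimated by \eqref{prod}. In the second, the terms in which both factors are differentiated are estimated by \eqref{prod}, applied to $R_l\pa_r\bs$ and $R_{l'}q$ with $j-2$ derivatives. In the remaining term $\int qR^a\pa_r\bs\cdot\varphi$, we move one field onto $q\varphi$. By \eqref{sb}, the total is $\les(\ep\|q\|_{j-1}+\Xi|q|_1)\|\varphi\|_{H^1}$.

Together with \eqref{qb}, we have shown $\|R^a(\ff-\br\na H)\|_*\les\ep\cF_j+\fe_j$. Since $\|R^a(\br\na H)\|_*\les D_j$, absorption gives
\begin{equation}\label{fb}
\cF_j\les D_j+\fr_j,\qquad\|R^a(\ff-\br\na H)\|_*\les\fe_j .
\end{equation}
This also proves \eqref{K2}.

\emph{Step 3. The momentum equation.} Test \eqref{main} with $e\times\eta$. The viscous term vanishes, and so does the term with $v_t$, by \eqref{mom}. Since $\sigma_{e\times x}=0$,
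\[
\langle\ff,e\times\eta\rangle=\langle\ff,e\times\xi\rangle+\langle\ff-\br\na H,e\times x\rangle=O(\ep D_0)|e| .
\]
The inertia tensor is uniformly positive, so $|\dot\omega|\les\ep D_0$. The bound for
\[
\cN=\dv(\cO_1\na v)-(\ff-\br\na H)-\br\,(2\omega\times v+\dot\omega\times\eta)
\]
now follows from \eqref{tame} and \eqref{fb}.

\emph{Step 4. The equation for $H$.} We have
\begin{equation}\label{ht}
h_t=-p'(\br)\dv v+d\,\cO_1\na v+\psi_t-\dot c_0,
\end{equation}
and $\cT\sigma_v=-p'(\br)\dv v+\psi'[v]$. So $\cR$ is the sum of $d\,\cO_1\na v$, the mean-free part of $\psi_t-\psi'[v]$, and $k_t$. The first two are controlled by \eqref{tame} and Lemma \ref{grav}. By \eqref{hb},
\[
k_t=\cP\big(b_t\pa_r(d\iota)\big)+\cP\big(b\,\pa_r(d\iota_t)\big)+\cP\big(b_tG\cdot n+b\,G_t\cdot n\big),
\]
where $b_t$ and $\iota_t$ have the form $\cO_0\na v$. Apply \eqref{P2} to the first two terms. To the third apply the $H^1$ bound for $\cP$, \eqref{prod} and Lemma \ref{grav}. When $j=0$, use the $H^1$ bound for the first term as well, with $|\pa_r(d\iota)|_0\les\ep$. This gives $\|R^ak_t\|_W\les\fe_j$.
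\end{proof}

\subsection{Lower-order estimates}\label{s3}

\begin{lemma}\label{low}
For $t\in[0,T]$,
\[
D_0^2(t)+\int_t^T\big(D_0^2+\|\sr v_t\|^2\big)ds\les\min\big\{\ep_0^2,\ \ep^2(1+t)^{-1-\beta}\big\}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1. A Lyapunov functional.} By Lemma \ref{coer}, there is a unique $\varsigma(t)\in Y_0^*$ with $\int\sigma\cT\varsigma=\int\sigma H$ for all $\sigma\in Y_0^*$, and $\cB(\varsigma)\les\|H\|_Y^2$. By \eqref{mom}, $\sigma_v\in Y_0^*$. Hence
\[
\frac12\frac d{dt}\cB(\varsigma)=\int\varsigma H_t=\int H\sigma_v+\int\varsigma\cR .
\]
Testing the first equation of \eqref{sys} with $v$, we get
\begin{equation}\label{en0}
\frac12\frac d{dt}\big(\|\sr v\|^2+\cB(\varsigma)\big)+\int S(\na v):\na v=\langle\cN,v\rangle+\int\varsigma\cR .
\end{equation}
By \eqref{mom}, $|\int\br\,x\times v|\les\ep\|v\|$. Korn's inequality therefore gives $\int S(\na v):\na v\gtrsim\|v\|_{H^1}^2$.

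To bound the last term, write $\varsigma=wH+\varsigma_1$. By \eqref{dual} and \eqref{K1}, $\|wH\|_{W^*}\les D_0$. Consequently $\int\varsigma_1$, $\int x\varsigma_1$ and $\|K(wH)\|_Y$ are $O(D_0)$. Moreover, $\int\sigma\cT\varsigma_1=\int\sigma K(wH)$ for $\sigma\in Y_0^*$. Subtract from $\varsigma_1$ a combination of four fixed test functions, with coefficients $O(D_0)$, to obtain an element of $Y_0^*$, and use this element as $\sigma$. Lemma \ref{coer} gives $\|\varsigma_1\|_{Y^*}\les D_0$. Thus $|\int\varsigma\cR|\les D_0\|\cR\|_W$, and the right side of \eqref{en0} is $O(\ep D_0^2)$.

To recover the rest of $D_0$, let $\mathbf z=\br v+\br\na H$. Then
\begin{equation}\label{z}
\mathbf z_t+\mathbf z=\br v+\dv S(\na v)+\cN+\br\na H_t,
\end{equation}
so $\frac d{dt}\|\mathbf z\|_*^2+\|\mathbf z\|_*^2\les\|v\|_{H^1}^2+\ep^2D_0^2$. For a small fixed $c_2>0$, the functional $E_0=\|\sr v\|^2+\cB(\varsigma)+c_2\|\mathbf z\|_*^2$ therefore satisfies $E_0'+cD_0^2\le0$.

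\emph{Step 2. The time derivative.} The viscous form is symmetric, and its coefficients have time derivative $O(\kappa)$. By \eqref{force} and Lemma \ref{grav}, $\|\ff_t\|_*\les D_0$. Testing \eqref{main} with $v_t$, which is justified by difference quotients in $t$, gives
\[
\frac d{dt}\Big(\frac12\int\bS:\na v+\langle\ff,v\rangle\Big)+\frac12\|\sr v_t\|^2\les(1+\kappa^2)D_0^2 .
\]
By \eqref{fb}, $|\langle\ff,v\rangle|\les(E_0^{1/2}+\ep D_0)\|v\|_{H^1}$. Add a large multiple of $E_0$ and multiply by $\exp(-C\int_0^t\kappa^2)\sim1$. We obtain a functional $\cE\sim D_0^2+\cB(\varsigma)$ with
\begin{equation}\label{cE}
\cE'+c\big(D_0^2+\|\sr v_t\|^2\big)\le0,\qquad\cE(0)\les\ep_0^2 .
\end{equation}
The initial bound follows from \eqref{finite}.

\emph{Step 3. Decay.} Since $\pa_rH=(1+b)\pa_rh-\cP\Lambda(b\,\pa_rh)$, estimate \eqref{hb} gives $\|\pa_rH\|_{L^2(S^2)}\les\ep$ for every $r\in(1/2,1)$. Let $0<\lambda\le1/4$, and let $\br_\lambda$ and $\ell\sim\lambda\br_\lambda$ be the values of $\br$ and $\bar p$ at $d=\lambda$.

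On $\{d>\lambda\}$ we have $w\les\br^2/\ell$. On each sphere in $\{d<\lambda\}$, comparison with the average over $\{\lambda<d<2\lambda\}$ gives
\[
\|H\|_{L^2(S^2)}^2\les\lambda^{-1}\br_\lambda^{-2}\|\br H\|^2+\ep^2\lambda^2 .
\]
Since $\int_{1-\lambda}^1w\,dr\les\br_\lambda$ and $\lambda\les\ell^\beta$, we conclude that
\[
\cE\les D_0^2+\|H\|_Y^2\les\ell^{-1}D_0^2+\ep^2\ell^{1+\beta}.
\]
After enlarging the constant, this holds for all $\ell\in(0,1]$. By \eqref{cE}, $\cE'+c\ell\cE\le C\ep^2\ell^{2+\beta}$. Take $\ell=t_0/(t_0+t)$ with $t_0=3/c$ and integrate. This gives $\cE\les\ep^2(1+t)^{-1-\beta}$, and the lemma follows from \eqref{cE}.
\end{proof}

\subsection{Higher-order estimates}\label{s4}

\begin{lemma}\label{high}
We have $\displaystyle\sup_{[0,T]}\|\sr v\|_m^2+\int_0^T(D_m+\fr)^2dt\les\ep_0^2$.
\end{lemma}

\begin{proof}
\emph{Step 1. The differentiated system.} Let $1\le j=|a|\le m$ and $V=Z^av$, so that $\|V\|\les D_{j-1}$. We claim that
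\begin{equation}\label{sysa}
\br V_t-\dv S(\na V)+\br\na H_a=\cN_a\ \text{ in }\cV_a^*,\qquad\pa_tH_a=\sigma_V/w+\cR_a,
\end{equation}
with
\begin{equation}\label{erra}
\|\cN_a\|_{\cV_a^*}+\|\cR_a\|_{W_a}\les D_{j-1}+\fe_j .
\end{equation}
Here $W_a=W$ for angular $a$, and $W_a=dL^2$ otherwise.

If $a$ is angular, apply $R^a$ to \eqref{sys}. The fields $R_l$ commute with $\br$, $w$ and $K$, and their commutators with $\na$ have constant coefficients. So all commutator terms are $O(D_{j-1})$ in the norms of \eqref{erra}. Also $\|K\sigma_V\|_{H^1}\les\|V\|$. Lemma \ref{key} then gives \eqref{erra}.

If $a$ is not angular, apply $\br Z^a\br^{-1}$ to \eqref{main}, with $\ff=\br(I+\cO_1)\na h$. The viscous terms are covered by \eqref{comm} and \eqref{tame}, and the terms with $\omega$ by \eqref{K1}. By \eqref{H-1} and \eqref{prod},
\begin{gather*}
\|\br[Z^a,\na]h\|_{H^{-1}}\les\|\Pi\|_{j-1},\qquad\|\cO_1\br Z^a\na h\|_{H^{-1}}\les\ep\|\Pi\|_j,\\
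\|d\br\,[Z^a,\cO_1]\na h\|\les\ep\|\Pi\|_j+\Xi|\Pi|_1 .
\end{gather*}
This bounds $\cN_a$. Next, \eqref{ht} gives
\[
\cR_a=-[Z^a,p'(\br)\dv]v+Z^a(d\,\cO_1\na v)+Z^a\psi_t-\bar g\cdot V .
\]
Since $a$ is not angular, $\|\cR_a/d\|\les\|\na v\|_{j-1}+\|\cO_1\na v\|_j+\|G_t\|_{j-1}$. This proves the claim.

\emph{Step 2. Energy estimates.} By \eqref{finite}--\eqref{erra}, we have $V\in L^2(0,T;\cV_a)$, $\br V_t\in L^2(0,T;\cV_a^*)$ and $H_a\in H^1(0,T;Y)$. We may therefore test \eqref{sysa} with $V$:
\[
\frac12\frac d{dt}\big(\|\sr V\|^2+\|H_a\|_Y^2\big)+\int S(\na V):\na V=\langle\cN_a,V\rangle+\int wH_a\cR_a .
\]
The right side is $\les D_j(D_{j-1}+\fe_j)$. For angular $a$ this uses \eqref{dual}; otherwise it uses only $\|\br H_a\|\les D_j$. The quantity $\mathbf z_a=\br V+\br\na H_a$ satisfies the analogue of \eqref{z} in $\cV_a^*$. By Korn's inequality, for small $c_2$ the functional
\[
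E_j=\sum_{|a|=j}\big(\|\sr Z^av\|^2+\|H_a\|_Y^2+c_2\|\mathbf z_a\|_{\cV_a^*}^2\big)
\]
satisfies $E_j'+cD_j^2\le C(D_{j-1}^2+\fr^2)$. By \eqref{finite}, $E_j(0)\les\ep_0^2$. Induction on $j$, starting from Lemma \ref{low}, gives
\begin{equation}\label{top}
\sup_{[0,T]}\|\sr v\|_m^2+\int_0^TD_m^2\,dt\les\ep_0^2+\int_0^T\fr^2dt .
\end{equation}

\emph{Step 3. The remainder.} We have $\Xi(t)\les\ep_0+\int_0^tD_m$. By \eqref{boot}, Hardy's inequality in $t$ and the Cauchy--Schwarz inequality,
\[
\int_0^T\fr^2dt\les\ep^2\int_0^T\frac{\Xi^2}{(1+t)^2}dt+\ep^2\sup_{[0,T]}\frac{\Xi^2}{1+t}\les\ep^2\Big(\ep_0^2+\int_0^TD_m^2\,dt\Big).
\]
For small $\ep$, this is absorbed in \eqref{top}.
\end{proof}

\subsection{Pointwise estimates}\label{s5}
Put
\[
\mu_j=D_0^{1-j/m}(D_m+\fr)^{j/m},\qquad\mu=\mu_9+\|\sr v_t\|,\qquad\ep_1=\ep_0^{9/m}\ep^{1-9/m}=C_*^{-9/m}\ep .
\]
Lemmas \ref{low} and \ref{high}, H\"older's inequality and \eqref{delta} give $\int_t^T\mu^2\les\ep_1^2(1+t)^{-1-2\delta}$. Summing over dyadic time intervals,
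\begin{equation}\label{mu}
\int_t^T\mu\,ds\les\ep_1(1+t)^{-\delta},\qquad\int_0^T(1+t)\mu^2dt\les\ep_1^2 .
\end{equation}
We interpolate between the lowest and highest orders in \eqref{tame}, \eqref{K1} and \eqref{K2}. This applies to $\cF_j$ because the $R_l$ are skew-adjoint on $(H^1)^*$. We obtain
\begin{equation}\label{mid}
\|v\|_{1,j}+\|\cO_0\na v\|_j+\|\Pi\|_j+\cF_j\les\mu_j,\qquad\|q\|_8\les\mu_1^{1-\frac8{m-1}}\mu_m^{\frac8{m-1}}=\mu_9 .
\end{equation}
Below, $\mathsf m$ denotes any function on $\Sigma$ with $|\mathsf m|_2\les\mu$.

\begin{lemma}\label{ode}
On $\Sigma$,
\[
\na v=\cO_0\,q+\mathsf m,\qquad q_t+\nu^{-1}\varrho p'(\varrho)\,q=\bar p\,\mathsf m,\qquad|q(0)/\bar p|_2\les\ep_0 .
\]
Moreover, $\kappa\les|q|_2+\mu$.
\end{lemma}

\begin{proof}
Write $\dv\mathbb G=r^{-2}\pa_r(r^2\mathbb Gn)+\dv_\tau\mathbb G$, where $\dv_\tau$ is a first-order operator in the $R_l$ with smooth coefficients. By \eqref{main} and \eqref{mid},
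\[
\|r^{-2}\pa_r(r^2\bS n)-\ff\|\les\mu .
\]
By \eqref{force}, $\ff\cdot R_l\eta=R_l\Pi$. It follows that each of the functions
\[
R_lv,\qquad\bS n\cdot R_l\eta,\qquad n\cdot\bS n-q
\]
satisfies $\|\pa_r\phi\|+\|\phi\|_8\les\mu$. By \eqref{emb2}, all three are of type $\mathsf m$. The vectors $R_l\eta$ span $N^\perp$ uniformly, so
\[
\bS n=\frac{qN}{N\cdot n}+\mathsf m .
\]
On the other hand, $\na v\,A=J^{-1}\pa_rv\otimes N+\sum\cO_0R_lv$. Hence
\begin{equation}\label{Sn}
\bS n=J^{-1}\big(\nu_1|N|^2I+(\nu-\nu_1)N\otimes N\big)\pa_rv+\sum\cO_0R_lv .
\end{equation}
The matrix is uniformly positive, which gives $\na v=\cO_0q+\mathsf m$. Taking the scalar product with $N$ gives
\begin{equation}\label{div}
\nu\,(N\cdot n)\operatorname{tr}(\na v\,A)=q+\mathsf m .
\end{equation}

By \eqref{force},
\begin{equation}\label{qform}
q=p(\varrho)N\cdot n-\bar p+\mathcal I\big(n\cdot\dv_\tau\bP+\br\,n\cdot(g-\bar g)\big).
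\end{equation}
Since $\int_r^1\br\,ds\les\bar p$, we have $|\bar p^{-1}\mathcal I(\br\phi)|_2\les|\phi|_2$. By \eqref{emb1}, $|\br^{-1}\dv_\tau(\bar p\phi)|_2\les\|\phi\|_5$. These two facts and Lemma \ref{grav}, used at $t=0$ with $C\ep_0$ in place of $\ep$, give the bound for $q(0)$.

Now differentiate \eqref{qform} in $t$. We have $\bP_t=\bar p\,\cO_0\na v$ and $N_t=\sum\cO_0R_lv=\mathsf m$, and $g_t=\mathsf m$ by Lemma \ref{grav}. The same two facts and \eqref{mid} give
\[
q_t=-\varrho p'(\varrho)(N\cdot n)\operatorname{tr}(\na v\,A)+\bar p\,\mathsf m .
\]
With \eqref{div}, this is the equation for $q$.

It remains to bound $\kappa$. On $\{r\le1/2\}$, the contributions of $\na v$ and $\Pi$ are $O(\mu)$ by \eqref{emb1} and \eqref{mid}. Also $|\dot\omega|\les\mu$. So only $\Pi$ on $\Sigma$ is left. The formula for $f_n$ preceding \eqref{id} gives
\[
|d\br\,\pa_rh|_1\les|df_n|_1+|d\na_\tau\Pi|_1\les|q|_2+\mu .
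\]
Integrating from $r=1/2$ and using $(d\br)^{-1}\sim\pa_r(\br^{-1})$, we get $|\Pi|_1\les|q|_2+\mu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
The coefficient $\varrho p'(\varrho)$ has the form $\bar p\,\cO_0$ and is at least $c\bar p$. So for a small fixed $c_3>0$, the function $\mathsf y=\sum_{|a|\le2}c_3^{|a|}|Z^aq|$ satisfies $\mathsf y_t+c\bar p\,\mathsf y\le C\bar p\mu$ at each point of $\Sigma$. Hence
\begin{equation}\label{y}
\mathsf y(x,t)\les\ep_0\bar p\,e^{-c\bar pt}+\int_0^t\bar p\,e^{-c\bar p(t-s)}\mu(s)\,ds .
\end{equation}
Integrate in time and use \eqref{mu} and Lemma \ref{ode}. This gives
\[
\int_t^T\sum_{|a|\le2}|Z^a\na v(x,s)|\,ds\les\ep_1\big(e^{-c\bar pt/2}+(1+t)^{-\delta}\big).
\]
The same bound holds for $r\le1/2$, where the integrand is $O(\mu)$. This proves \eqref{A3}, and with $t=0$ it shows that $\sup|F-I|_2\les\ep_1$.

Next, split the integral in \eqref{y} at $s=t/2$, and note that $\bar p\,e^{-c\bar pt/2}\les(1+t)^{-1}$. Let $\mathcal M$ be the Hardy--Littlewood maximal function of $(1+s)^{1/2}\mu(s)1_{[0,T]}(s)$. Then
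\[
\kappa(t)\le\frac{C\ep_1}{1+t}+C(1+t)^{-1/2}\mathcal M(t),\qquad\int_0^T\mathcal M^2dt\les\ep_1^2,
\]
by the maximal theorem and \eqref{mu}. Since $\ep_1=C_*^{-9/m}\ep$, both bounds in \eqref{boot} are halved once $C_*$ is large. We then choose $\bar\ep$ so that $C_*\bar\ep$ is as small as required above. Estimates \eqref{A1} and \eqref{A2} follow from Lemmas \ref{low} and \ref{high}, \eqref{K1}, \eqref{mu} and \eqref{mid}.
\end{proof}

\subsection{Local existence and uniqueness of equilibria}\label{s6}

\begin{proof}[Proof of Proposition \ref{local}]
We work in the inertial frame, with $\omega=0$. Let $\mathbb X$ be the set of $\tilde v$ with
\[
\int_0^T\big(\|\tilde v\|_{1,m}^2+|\na\tilde v|_2^2\big)dt\le M^2 .
\]
It is complete in the metric of $L^2(0,T;H^1)$. Take $T\le1$ with $M\sqrt T\le\ep_*$. For $\tilde v\in\mathbb X$, form $F$, $A$ and $\ff$ from $\tilde\eta=X_0+\int_0^t\tilde v$. Then
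\[
|F-I|_2+\|F-I\|_8+\int_0^T|F_t|_0\,dt\les\ep_*,\qquad\|F-I\|_m\le\ep_0+1,\qquad|\ff|\les\br .
\]
Consider the linear problem
\[
\br v_t+\ff=\dv\bS,\qquad\bS=S(\na v\,A)\cof F,\qquad v(0)=V_0 .
\]
Its form is symmetric, and coercive on $H^1$ modulo $\|\sr v\|^2$. Galerkin's method, with the test functions $v$ and $v_t$, gives a unique solution with
\begin{equation}\label{L1}
\|v(t)\|_{H^1}^2+\int_0^t\|\sr v_t\|^2ds\les\|V_0\|_{H^1}^2+t .
\end{equation}

For the higher estimates we may assume that $\tilde\eta$ is smooth in $x$. Indeed, replace it by a sufficiently fine mollification of $s^{-1}\tilde\eta(sx,t)$, $s<1$. This increases the bounds above by at most a fixed factor, and the estimates below pass to the weak limit as $s\to1$.

For smooth coefficients, conormal regularity of $v$ follows inductively from difference quotients along the flows of the fields $Z$. These flows preserve $B$, and those of $d\pa_l$ fix $\pa B$, so the quotients lie in the spaces $\cV_a$. Testing the differentiated equations with $Z^av$, and using \eqref{comm}, \eqref{prod}, \eqref{force} and Lemma \ref{grav}, we obtain for $j\le m$
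\begin{equation}\label{L2}
\sup_{[0,T]}\|\sr v\|_j^2+\int_0^T\|v\|_{1,j}^2dt\les\ep_0^2+\sup_{[0,T]}\|F-I\|_j^2\int_0^T(1+|\na v|_0)^2dt .
\end{equation}
Apply \eqref{emb2} to $\bS n$ and $R_lv$. By \eqref{Sn}, and by \eqref{emb1} in the interior, $|\na v|_2\in L^2(0,T)$ and
\begin{equation}\label{L3}
|\na v|_2\les1+\|\sr v_t\|+\|v\|_{1,8}+\ep_*|\na v|_0 .
\end{equation}
For small $\ep_*$, estimates \eqref{L1}, \eqref{L3}, and \eqref{L2} with $j=8$ give $\int_0^T|\na v|_2^2\les1+\ep_0^2$. Then \eqref{L2} with $j=m$ shows that $v\in\mathbb X$, for an $M$ depending only on a bound for $\ep_0$.

For two inputs $\tilde v_1,\tilde v_2$, the proof of Lemma \ref{grav} gives $\|g_1-g_2\|\les\|F_1-F_2\|$. The basic energy estimate then yields
\[
\int_0^T\|v_1-v_2\|_{H^1}^2\les\int_0^T(1+|\na v_2|_0)^2\|F_1-F_2\|^2\les(1+M^2)T\int_0^T\|\tilde v_1-\tilde v_2\|_{H^1}^2 .
\]
For small $T$, the map $\tilde v\mapsto v$ is a contraction, and its fixed point is a strong solution. The last estimate, applied on successive short intervals, also proves uniqueness.
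\end{proof}

\begin{proof}[Proof of Proposition \ref{unique}]
Let $z=U_1-U_2$ and $U^s=U_2+sz$. Then $\rho_1-\rho_2=\theta z$, where $\theta=\int_0^1\Theta'(U^s)ds\ge0$. For small $\lambda$ we have $\pa_rU^s\le-c$ on $\{1/2\le r\le2\}$. Thus, along every ray and for $r_0\ge1/2$,
\[
\int_{r_0}^2\theta\,dr\les\Theta(\bar U(r_0)+\lambda).
\]
Also $\theta\to w$ locally uniformly in $B$ as $\lambda\to0$. Consequently $\theta\to w1_B$ in $L^1(B_2)$, and the integral of $\theta$ over any ball of radius $s$ is $O(s^2)$. From $\omega_l=\bI[\rho_l]^{-1}L_l$ we get
\[
|\omega_1-\omega_2|\les|L_1-L_2|+\lambda\|z\|_{L^\infty}.
\]

Suppose the estimate for $z$ fails for every small $\lambda$. Then there is a sequence of pairs with $\lambda\to0$, $z\ne0$ and $|L_1-L_2|=o(\|z\|_{L^\infty})$. The functions $\hat z=z/\|z\|_{L^\infty}$ satisfy
\[
\hat z=\mathrm{const}+K(\theta\hat z)+o(1)\ \text{ uniformly on }B_2,\qquad\int\theta\hat z=0,\qquad\int y\,\theta\hat z=0 .
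\]
By the $O(s^2)$ bound, the functions $K(\theta\hat z)$ are bounded and equicontinuous. So a subsequence of $\hat z$ converges uniformly to some $z_*$ with $\|z_*\|_{L^\infty}=1$. The limit satisfies $z_*=\mathrm{const}+K\sigma$ with $\sigma=wz_*1_B\in Y_0^*$. Then $\cB(\sigma)=0$, so $\sigma=0$ by Lemma \ref{coer}. Hence $z_*$ is constant and vanishes on $B$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} J.-J. Aly and J. P\'erez, On the stability of a gaseous sphere against non-radial perturbations, \emph{Mon. Not. R. Astron. Soc.} 259 (1992), 95--103.

\bibitem{Cao} H. Cao, Nonlinear stability of linearly expanding Goldreich--Weber solutions for the Navier--Stokes--Poisson system with degenerate viscosity under radial perturbations, arXiv:2607.28960.

\bibitem{CLW} M. Cheng, Z. Lin and Y. Wang, Turning point principle for the stability of viscous gaseous stars, arXiv:2301.07328.

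\bibitem{CLW2} M. Cheng, Z. Lin and Y. Wang, Secular instability and the turning-point principle for rigidly rotating viscous stars, arXiv:2609.10098.

\bibitem{Gues} O. Gu\`es, Probl\`eme mixte hyperbolique quasi-lin\'eaire caract\'eristique, \emph{Comm. Partial Differential Equations} 15 (1990).

\bibitem{GWW} G. Gui, C. Wang and Y. Wang, Local well-posedness of the vacuum free boundary of 3-D compressible Navier--Stokes equations, arXiv:1905.09456.

\bibitem{GT} Y. Guo and I. Tice, Almost exponential decay of periodic viscous surface waves without surface tension, \emph{Arch. Ration. Mech. Anal.} 207 (2013).

\bibitem{J} J. Jang, Local well-posedness of dynamics of viscous gaseous stars, \emph{Arch. Ration. Mech. Anal.} 195 (2010).

\bibitem{JT} J. Jang and I. Tice, Instability theory of the Navier--Stokes--Poisson equations, \emph{Anal. PDE} 6 (2013).

\bibitem{LinWZ} Z. Lin, Y. Wang and H. Zhu, Nonlinear stability of non-rotating gaseous stars, \emph{Math. Ann.} 391 (2025), 843--880.

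\bibitem{LZ} Z. Lin and C. Zeng, Separable Hamiltonian PDEs and turning point principle for stability of gaseous stars, \emph{Comm. Pure Appl. Math.} 75 (2022).

\bibitem{LS} T. Luo and J. Smoller, Nonlinear dynamical stability of Newtonian rotating and non-rotating white dwarfs and rotating supermassive stars, \emph{Comm. Math. Phys.} 284 (2008).

\bibitem{LWZ} T. Luo, Y.-L. Wang and H. Zeng, Nonlinear asymptotic stability of gravitational hydrostatic equilibrium for viscous white dwarfs with symmetric perturbations, arXiv preprint, January 2022.

\bibitem{LXZ} T. Luo, Z. Xin and H. Zeng, On nonlinear asymptotic stability of the Lane--Emden solutions for the viscous gaseous star problem, \emph{Adv. Math.} 291 (2016); arXiv:1506.03906.

\bibitem{LXZ2} T. Luo, Z. Xin and H. Zeng, Nonlinear asymptotic stability of the Lane--Emden solutions for the viscous gaseous star problem with degenerate density dependent viscosities, \emph{Comm. Math. Phys.} 347 (2016); arXiv:1507.01069.

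\bibitem{MR} N. Masmoudi and F. Rousset, Uniform regularity and vanishing viscosity limit for the free surface Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 223 (2017).

\bibitem{Rein} G. Rein, Non-linear stability of gaseous stars, \emph{Arch. Ration. Mech. Anal.} 168 (2003), 115--130.

\bibitem{St} G. Str\"ohmer, Asymptotic estimates for a perturbation of the linearization of an equation for compressible viscous fluid flow, \emph{Studia Math.} 185 (2008), 99--125.

\bibitem{SZ} G. Str\"ohmer and W. Zaj\c aczkowski, On the existence and properties of the rotationally symmetric equilibrium states of compressible barotropic self-gravitating fluids, \emph{Indiana Univ. Math. J.} 46 (1997), 1181--1220.

\bibitem{WZZ} D. Wang, J. Zhang and S. Zhu, On a local existence theorem for the evolution equation of viscous gaseous stars in a physical vacuum, arXiv:2606.22822.

\end{thebibliography}

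\end{document}
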